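\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\supp{\operatorname{supp}}
\def\Hom{\operatorname{Hom}}

\title{Return probabilities of non-symmetric random walks on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random walks on finitely generated groups with no symmetry assumption. We prove that, once an explicit exponential factor is removed, the logarithm of the return probability is comparable to that of the simple random walk. On amenable groups the subexponential correction is therefore a group invariant. For lazy walks with equal drifts we also compare all transition probabilities pointwise.
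\end{abstract}

\section{Introduction}

The subject of this paper is the large time behavior of non-symmetric random walks on groups. Given a probability measure $\mu$ on an infinite finitely generated group $G$, we consider the convolution operator
\begin{equation}
P_\mu h(x)=\sum_{g\in G}\mu(g)h(xg)
\end{equation}
and the probability $\mu^{*n}(e)$ that the associated walk is back at its starting point after $n$ steps. Our aim is to determine $\mu^{*n}(e)$ beyond its exponential order, and to decide whether the correction depends on $\mu$ or only on $G$.

For symmetric walks this question has a long history. Kesten \cite{Kes} proved that the decay is subexponential exactly when $G$ is amenable. Gerl \cite{Ger} conjectured that a correction of power type is a group invariant, and Cartwright \cite{Car} refuted this on certain non-amenable free products. On amenable groups the invariance holds in a coarse sense. By the theorem of Pittet and Saloff-Coste \cite{PS00}, all symmetric generating measures with finite second moment have the same decay $\phi(n)$, up to constants and a linear change of time.

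Much less is known without symmetry. Groups of polynomial growth were treated by Alexopoulos \cite{Al02}. On general groups there are upper bounds, see \cite{VSC}, \cite{Mat}, \cite{Dun}. The exponential rate was identified recently by Dougall and Sharp \cite{DS}, who showed that on amenable groups
\begin{equation}\label{DS}
\limsup_{n\to\infty}\mu^{*n}(e)^{1/n}=\rho:=\min_{p\in\Hom(G,\mathbb R)}\sum_g\mu(g)e^{p(g)},
\end{equation}
and deduced a ratio limit theorem. To the best of our knowledge, $\rho^ne^{-o(n)}$ has been the only lower bound valid on all amenable groups, and the non-symmetric counterpart of \cite{PS00} has remained open. We prove that on every group the logarithm of $\rho^{-n}\mu^{*n}(e)$ is comparable to $\log\phi(n)$. Under a mild regularity condition on $\phi$ we obtain equivalence in the exact sense of \cite{PS00}.

The difficulty lies in the lower bound. For symmetric $\mu$ the number $\mu^{*2n}(e)$ is the squared $\ell^2$-norm of $\mu^{*n}$, and the spectral theorem applies. In general it is the scalar product of two different functions, the distributions of the walk and of its reversal, which might be concentrated on different sets. For polynomial growth a parabolic Harnack inequality excludes this, but that inequality fails on all other groups.

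We follow the strategy that Piatnitski and Rybalko \cite{PR} developed for the bottom of the spectrum of non-selfadjoint convolution type operators in $\mathbb R^d$. They remove the drift by an exponential factorization at the extremum of the effective Hamiltonian, following \cite{Cap}. They also avoid the Harnack inequality by working with the logarithm $W$ of a positive solution. The equation bounds exponentials of the increments of $W$, and this one-sided information gives a two-sided integral bound on the gradient \cite[Lemma 4.2]{PR}. We take for $W$ half the logarithm of the ratio of the backward and forward heat kernels. The new step is to show that averages of its gradient form a homomorphism $G\to\mathbb R$, up to an error of the order of the energy. A walk without drift annihilates homomorphisms. This allows us to deform it to a symmetric walk while keeping control of its transition probabilities.

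Several other ideas are borrowed. Weighted averages of the logarithm of a heat kernel go back to Nash \cite{Nas}. Forward and backward entropies of a bridge are standard in the study of the Schr\"odinger problem \cite{Leo}. The von Neumann trace was used for return probabilities in \cite{PS00}, and the exponential tilt on groups appears in \cite{Al02}, \cite{DS}. Our bilinear estimate can be seen as a weighted form of the sector condition for centered walks, cf. \cite{Mat}, \cite{Dun}.

The main result, Theorem \ref{main}, is stated in Section \ref{setup}. In Section \ref{equal} we treat lazy walks with equal drifts, for which a pointwise comparison holds. Theorem \ref{main} is proved in Section \ref{general}.

\section{Problem setup. Two-sided bound for the return probability}\label{setup}

We write $\mu_n=\mu^{*n}$ and $\check\mu(g)=\mu(g^{-1})$, and $\|\cdot\|$ denotes the norm of $\ell^2(G)$. Fix a finite symmetric generating set $S_0$ containing the identity $e$. Let $|g|$ be the word length, let $\nu^0$ be the uniform measure on $S_0$, and set
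\[
\phi(t)=\nu^0_{2\lfloor t\rfloor}(e),\qquad \Phi(t)=-\log\phi(t),\qquad t\ge0.
\]
The function $\Phi$ is nondecreasing, unbounded, and subadditive on the integers. The notation $f\simeq\phi$ means that $C^{-1}\phi(Cn)\le f(n)\le C\phi(n/C)$ for some $C$ and all large $n$. We use two results of \cite{PS00}:
\begin{itemize}
\item[(a)] if $\sigma$ is a symmetric probability measure with finite second moment whose support generates $G$, then $\sigma_{2n}(e)\simeq\phi(n)$;
\item[(b)] the function $\phi$ of a subgroup of finite index is $\simeq$-equivalent to that of $G$.
\end{itemize}

Let $\mathcal H=\Hom(G,\mathbb R)$, a finite-dimensional space. The \emph{drift} of a measure $\mu$ is the functional $p\mapsto\sum_g\mu(g)p(g)$ on $\mathcal H$, and $\mu$ is \emph{centered} if its drift is zero. We assume that
\begin{equation}\label{nondeg}
\supp\mu\ \text{generates}\ G\ \text{as a semigroup},
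\end{equation}
and that for some $p_0\in\mathcal H$
\begin{equation}\label{moment}
\sum_g\mu(g)e^{p_0(g)}|g|^2<\infty,\qquad \sum_g\mu(g)e^{p_0(g)}p(g)=0\quad\forall p\in\mathcal H.
\end{equation}
By Jensen's inequality $p_0$ is then a minimum point in \eqref{DS}, so $\rho=\sum_g\mu(g)e^{p_0(g)}$. The probability measure $\tilde\mu=\rho^{-1}e^{p_0}\mu$ is centered, has finite second moment, and
\begin{equation}\label{factor}
\mu_n(x)=\rho^ne^{-p_0(x)}\tilde\mu_n(x).
\end{equation}

Every centered measure with finite second moment satisfies \eqref{moment}, with $p_0=0$ and $\rho=1$. Condition \eqref{moment} also follows from \eqref{nondeg} if $\mu$ has finite support, or has all exponential moments. Indeed, the sum in \eqref{DS} is then a smooth convex function of $p$. It tends to infinity along every ray, since each $p\ne0$ is positive somewhere on $\supp\mu$. Hence it has a critical point.

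The \emph{period} of $\mu$ is $q=\gcd\{n\ge1:\mu_n(e)>0\}$.

\begin{thm}\label{main}
Let $\mu$ satisfy \eqref{nondeg} and \eqref{moment}. There is $C\ge1$ such that, for all large $n$ divisible by $q$,
\begin{equation}\label{twosided}
\frac1C\,\phi(Cn)\Bigl(\frac{\phi(Cn)}{\phi(n/C)}\Bigr)^{C}\le\rho^{-n}\mu_n(e)\le C\phi(n/C).
\end{equation}
In particular, with a larger $C$,
\begin{equation}\label{logeq}
\rho^ne^{-C\Phi(n)}\le\mu_n(e)\le\rho^ne^{-\Phi(n)/C}.
\end{equation}
\end{thm}

\noindent
The theorem holds on every group. It is of interest in the amenable case, where $\Phi(n)=o(n)$ by Kesten's theorem. By subadditivity, \eqref{logeq} follows from \eqref{twosided}.

\begin{cor}\label{cor}
Let $\mu$ satisfy \eqref{nondeg} and \eqref{moment}.
\begin{itemize}
\item[(i)] Suppose that either $\inf_n\phi(2n)/\phi(n)>0$, or $\Phi(Ln)\ge2\Phi(n)$ for some integer $L$ and all large $n$. Then $\rho^{-n}\mu_n(e)\simeq\phi(n)$ along the multiples of $q$.
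\item[(ii)] If $G$ is amenable and $q=1$, then for each $g\in G$
\[
\frac{\mu_n(g)}{\mu_n(e)}=e^{-p_0(g)}+O\Bigl(\sqrt{\Phi(n)/n}\Bigr)\quad\text{as }n\to\infty.
\]
\end{itemize}
\end{cor}

Part (ii) gives a rate in the ratio limit theorem of \cite{DS}. The first alternative in (i) covers groups of polynomial growth of degree $D$, where we recover the order $\rho^nn^{-D/2}$ known from \cite{Al02}. The second holds whenever $\Phi(n)$ is comparable to $n^\alpha(\log n)^\beta$ with $\alpha>0$. From the known symmetric estimates \cite{Al92}, \cite{VSC}, \cite{PS02} we obtain, for instance,
\[
\rho^{-n}\mu_n(e)\simeq
\begin{cases}
\exp(-n^{1/3}) & \text{on polycyclic groups of exponential growth},\\
\exp(-n^{d/(d+2)}) & \text{on }(\mathbb Z/2\mathbb Z)\wr\mathbb Z^d,\\
\exp\bigl(-n^{d/(d+2)}(\log n)^{2/(d+2)}\bigr) & \text{on }\mathbb Z\wr\mathbb Z^d.
\end{cases}
\]

\begin{rem}
The second moment cannot be replaced by a lower one in \eqref{twosided}, as symmetric stable-like walks on $\mathbb Z$ show. We do not decide whether the equivalence in Corollary \ref{cor}(i) holds when $\phi$ satisfies neither of the two conditions there. For such groups the result is \eqref{twosided}--\eqref{logeq}.
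\end{rem}

\section{Case of equal drifts}\label{equal}

In this section $\mu$ and $\nu$ are probability measures on $G$ such that
\begin{equation}\label{pair}
\begin{gathered}
S:=\supp\nu\ \text{is finite and generates $G$ as a semigroup},\quad e\in S\subset\supp\mu,\\
\sum_g\mu(g)|g|^2<\infty,\qquad \sum_g(\mu(g)-\nu(g))p(g)=0\quad\forall p\in\mathcal H.
\end{gathered}
\end{equation}
Neither measure has to be symmetric or centered. For $A\subset G$, let $\mu^A_n(x,y)$ be the probability that the $\mu$-walk goes from $x$ to $y$ in $n$ steps with all its positions in $A$. In particular, $\mu_n^G(x,y)=\mu_n(x^{-1}y)$.

\begin{thm}\label{compare}
Under \eqref{pair} there is $K\ge1$, depending only on $\mu$ and $\nu$, such that
\[
\mu_n^A(x,y)\ge\nu_n^A(x,y)^K\qquad\text{for all } A\subset G,\ n\ge1,\ x,y\in A.
\]
\end{thm}

If the two supports coincide, $\mu$ and $\nu$ can be exchanged. The logarithms of the two heat kernels are then comparable, uniformly in space and time.

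\begin{rem}
The theorem has a consequence for the bottom of the spectrum, analogous to the two-term formula of \cite{PR}. Let $\mu$ satisfy \eqref{moment} and $S_0\subset\supp\mu$. For finite $A$ let $r_\mu(A)$ be the spectral radius of $P_\mu$ restricted to $A$, and put $\lambda(A)=1-r_{\nu^0}(A)$. Then
\[
C^{-1}\lambda(A)\le1-r_\mu(A)/\rho\le C\lambda(A)
\]
with $C$ independent of $A$. Indeed, $r_\mu=\rho\,r_{\tilde\mu}$, and Theorem \ref{compare} gives $r_{\tilde\mu}\ge(1-\lambda)^K\ge1-K\lambda$. Conversely, a Perron vector $h$ with $\|h\|=1$, extended by zero, satisfies $1-r_{\tilde\mu}=\frac12\sum_{x,g}\tilde\mu(g)(h(xg)-h(x))^2\ge c\lambda$.
\end{rem}

Until the end of this section, constants $C$ depend only on $G,S_0,\mu,\nu$.

\subsection{Reduction to a bilinear inequality}\label{reduction}

Fix $A$, $n$ and $x_0,z\in A$ with $\nu_n^A(x_0,z)>0$. For $\theta\in[0,1]$ put $\sigma=\nu+\theta(\mu-\nu)$. By \eqref{pair} we have $\sigma\ge c_0$ on $S$, with $c_0>0$ independent of $\theta$. Hence
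\[
Z(\theta)=\sigma_n^A(x_0,z)
\]
is a polynomial that is positive on $[0,1]$. Introduce the forward and backward kernels
\[
u_k(x)=\sigma_k^A(x_0,x),\qquad v_k(x)=\sigma^A_{n-k}(x,z),\qquad 0\le k\le n.
\]
They vanish outside $A$, each has sum at most one, and $\sum_xu_k(x)v_k(x)=Z$. For nonnegative $u,v\in\ell^1(G)$ define
\begin{align*}
\B(u,v)&=\sum_g(\mu(g)-\nu(g))\sum_xu(x)v(xg),\\
\D(u,v)&=\sum_{s\in S}\sum_x\Bigl[u(x)\bigl(\sqrt{v(xs)}-\sqrt{v(x)}\bigr)^2+v(xs)\bigl(\sqrt{u(x)}-\sqrt{u(xs)}\bigr)^2\Bigr].
\end{align*}
The product rule gives
\begin{equation}\label{deriv}
Z'(\theta)=\sum_{k=0}^{n-1}\B(u_k,v_{k+1}).
\end{equation}
We will bound $\B$ from below in terms of $\D$. The latter is controlled by
\[
F_k=\frac1Z\sum_xu_k(x)v_k(x)\log\frac{u_k(x)}{v_k(x)},
\]
where terms with $u_kv_k=0$ are omitted. The series converges absolutely, since $t|\log t|\le1$ on $[0,1]$.

\begin{lem}\label{entropy}
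For $0\le k<n$ we have $\D(u_k,v_{k+1})\le CZ(F_k-F_{k+1})$. Moreover, $F_0=-F_n=\log(1/Z)$, and for all $k$
\begin{equation}\label{jensen}
-\log\frac{\|v_k\|^2}{Z}\le F_k\le\log\frac{\|u_k\|^2}{Z}.
\end{equation}
\end{lem}

\begin{proof}
The values of $F_0$ and $F_n$ are immediate. Inequalities \eqref{jensen} follow from Jensen's inequality for the probability measure $u_kv_k/Z$.

Consider three probability measures on pairs $(x,g)\in G\times G$:
\begin{gather*}
\pi=Z^{-1}u_k(x)\sigma(g)v_{k+1}(xg),\\
\pi^+=Z^{-1}u_k(x)v_k(x)\sigma(g),\qquad \pi^-=Z^{-1}\sigma(g)u_{k+1}(xg)v_{k+1}(xg).
\end{gather*}
Under $\pi$, the law of $x$ is $u_kv_k/Z$ and the law of $xg$ is $u_{k+1}v_{k+1}/Z$. Therefore
\[
\sum\pi\log\frac\pi{\pi^+}+\sum\pi\log\frac\pi{\pi^-}=F_k-F_{k+1}.
\]
Each relative entropy is at least $\sum(\sqrt\pi-\sqrt{\pi^\pm})^2$. Keeping only $g\in S$, we get
\begin{multline*}
\sum_{s\in S}\sum_x\Bigl[u_k(x)\bigl(\sqrt{v_{k+1}(xs)}-\sqrt{v_k(x)}\bigr)^2\\
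+v_{k+1}(xs)\bigl(\sqrt{u_k(x)}-\sqrt{u_{k+1}(xs)}\bigr)^2\Bigr]\le\frac Z{c_0}(F_k-F_{k+1}).
\end{multline*}
To pass to $\D(u_k,v_{k+1})$, use the triangle inequality and the fact that $e\in S$. In the first square combine the terms indexed by $(x,s)$ and $(x,e)$. In the second combine those indexed by $(x,s)$ and $(xs,e)$.
\end{proof}

\subsection{Averaged gradient estimate}

\begin{prop}\label{bilinear}
Under \eqref{pair}, $\B(u,v)\ge-C\D(u,v)$ for all nonnegative $u,v\in\ell^1(G)$.
\end{prop}

\begin{proof}
Both sides are continuous in $\ell^1(G)$, so we may assume $u,v>0$. Write
\[
u=\psi e^{-W},\qquad v=\psi e^{W},\qquad \psi_g(x)=\psi(xg),\qquad\nabla_gW(x)=W(xg)-W(x),
\]
and set
\[
f(g)=\sum_xu(x)v(xg)=\sum_x\psi\,\psi_g\,e^{\nabla_gW}.
\]
We will find $p\in\mathcal H$, depending on $u$ and $v$, such that with $\D=\D(u,v)$
\begin{align}
f(g)-f(e)-p(g)&\ge-C|g|^2\D&&\forall g\in G,\label{below}\\
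f(s)-f(e)-p(s)&\le C\D&&\forall s\in S.\label{above}
\end{align}
This suffices, because \eqref{pair} gives $\B=\sum_g(\mu(g)-\nu(g))(f(g)-f(e)-p(g))$. We apply \eqref{below} to the sum against $\mu$ and \eqref{above} to the sum against $\nu$.

For $s\in S$ let $\beta_s=\sqrt{\psi\psi_s}$ and $\alpha_s(x)=\sqrt{u(x)v(xs)}$, so that $\alpha_s=\beta_se^{\nabla_sW/2}$. Then $\D=\sum_{s\in S}(\|\alpha_s-\psi\|^2+\|\alpha_s-\psi_s\|^2)$. Since $\beta_s$ lies between $\psi$ and $\psi_s$,
\begin{equation}\label{basic}
\|\psi_s-\psi\|\le\sqrt{2\D},\qquad\|\alpha_s-\beta_s\|\le\sqrt\D.
\end{equation}
Below, a \emph{word} is a sequence $\gamma=(s_1,\dots,s_k)$, $k\ge1$, of elements of $S$. Its prefixes are $g_0=e$ and $g_i=s_1\cdots s_i$, and it represents $g_k$. Every $g\ne e$ is represented by a word of length at most $C|g|$.

\medskip\noindent
\emph{Step 1: a two-sided bound on the gradient.}
From \eqref{basic} and $e^{t/2}-1\ge t/2$ we have the one-sided bound
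\begin{equation}\label{onesided}
\|\beta_s(\nabla_sW)^+\|\le2\sqrt\D.
\end{equation}
For each $s\in S$ fix a word that begins with $s$ and represents $e$. Let $B$ be the finite set of all prefixes of these words, so $S\subset B$, and put
\[
\chi(x)=\min_{b\in B}\psi(xb).
\]
Along the closed path that starts at $x$ and follows the word chosen for $s$, the increments of $W$ sum to zero. Hence
\[
|\nabla_sW(x)|\le\sum_i\bigl(\nabla_{s_i}W(xg_{i-1})\bigr)^+.
\]
Also $\chi(x)\le\beta_{s_i}(xg_{i-1})$ for every $i$, and $0\le\psi-\chi\le\sum_{b\in B}|\psi-\psi_b|$. Thus \eqref{onesided} and \eqref{basic} yield
\begin{equation}\label{gradient}
\|\chi\nabla_sW\|\le C\sqrt\D,\qquad\|\psi-\chi\|\le C\sqrt\D.
\end{equation}
Since $\chi\in\ell^2(G)$, the averages
\[
\ell(s)=\sum_x\chi(x)^2\,\nabla_sW(x),\qquad s\in S,
\]
are given by absolutely convergent series.

\medskip\noindent
\emph{Step 2: the averages are close to a homomorphism.}
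Let $\gamma$ be a word of length $k$ representing $g$, and set
\[
m_\gamma(x)=\min_{0\le i\le k}\chi(xg_i),\qquad I_\gamma=\sum_xm_\gamma(x)^2\,\nabla_gW(x).
\]
For $0\le i\le k$,
\[
0\le\psi_{g_i}(x)-m_\gamma(x)\le\sum_{j=1}^k|\psi(xg_j)-\psi(xg_{j-1})|+\sum_{j=0}^k(\psi-\chi)(xg_j).
\]
By \eqref{basic} and \eqref{gradient} it follows that
\begin{equation}\label{path}
\|\psi_{g_i}-m_\gamma\|\le Ck\sqrt\D.
\end{equation}
Expanding $\nabla_gW$ along the word and shifting the summation variable in $\ell(s_i)$, we obtain
\[
\sum_{i=1}^k\ell(s_i)-I_\gamma=\sum_{i=1}^k\sum_x\bigl(\chi(xg_{i-1})^2-m_\gamma(x)^2\bigr)\nabla_{s_i}W(xg_{i-1}).
\]
The difference of squares lies between $0$ and $2(\psi_{g_{i-1}}(x)-m_\gamma(x))\chi(xg_{i-1})$. The Cauchy--Schwarz inequality, \eqref{gradient} and \eqref{path} therefore give
\begin{equation}\label{additive}
|\ell\cdot N_\gamma-I_\gamma|\le Ck^2\D,
\end{equation}
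where $N_\gamma\in\mathbb R^S$ counts the occurrences of each letter in $\gamma$.

Let $R\subset\mathbb R^S$ be the span of the vectors $N_\gamma$ over all words representing $e$. Choose a basis of $R$ among these vectors; the choice depends only on $G$ and $S$. For such words $I_\gamma=0$. So by \eqref{additive} the orthogonal projection of $\ell$ onto $R$ has norm at most $C\D$. Let $\ell'$ be the projection of $\ell$ onto $R^\perp$, and define $p(g)=\ell'\cdot N_\gamma$ for any word $\gamma$ representing $g$. The value does not depend on $\gamma$, as one sees by appending a fixed word for $g^{-1}$. Hence $p\in\mathcal H$, and
\begin{equation}\label{hom}
|\ell(s)-p(s)|\le C\D\quad(s\in S),\qquad |I_\gamma-p(g)|\le Ck^2\D.
\end{equation}

\medskip\noindent
\emph{Step 3: proof of \eqref{below}.}
For $0<m\le b$ and $t\in\mathbb R$,
\begin{equation}\label{legendre}
b^2e^t\ge b^2+m^2t-3(b-m)^2.
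\end{equation}
Indeed, with $r=m/b$, the maximum of $r^2t-e^t+1$ over $t$ is
\[
2r^2\log r-r^2+1\le2r^2(r-1)+1-r^2=(1-r)^2(1+2r)\le3(1-r)^2.
\]
Let $g\ne e$ be represented by a word $\gamma$ of length $k\le C|g|$. Apply \eqref{legendre} with $b=\sqrt{\psi\psi_g}$, $m=m_\gamma$, $t=\nabla_gW$, and sum over $x$. Since $b\le\max(\psi,\psi_g)$, estimate \eqref{path} gives
\[
f(g)\ge\sum_x\psi\psi_g+I_\gamma-Ck^2\D.
\]
By \eqref{basic}, $\sum_x\psi\psi_g=f(e)-\frac12\|\psi_g-\psi\|^2\ge f(e)-k^2\D$. Now \eqref{below} follows from \eqref{hom}. For $g=e$ it is trivial.

\medskip\noindent
\emph{Step 4: proof of \eqref{above}.}
Fix $s\in S$ and abbreviate $\alpha=\alpha_s$, $\beta=\beta_s$, $t=\nabla_sW$. Note that $\chi\le\beta$. We have the identity
\[
\alpha^2-\beta^2=(\alpha-\beta)^2+2\Bigl(\beta-\frac{\chi^2}\beta\Bigr)(\alpha-\beta)+2\chi^2(e^{t/2}-1).
\]
Here $0\le\beta-\chi^2/\beta\le2(\beta-\chi)$. Also $2(e^{t/2}-1)\le t+t^2+(e^{t/2}-1)^2$. This follows from $e^y-1-y\le y^2/2$ for $y\le0$ and from $y-\log(1+y)\le y^2/2$ for $y\ge0$. Since $\chi|e^{t/2}-1|\le|\alpha-\beta|$, we arrive at
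\[
\alpha^2\le\beta^2+\chi^2t+\chi^2t^2+2(\alpha-\beta)^2+4(\beta-\chi)|\alpha-\beta|.
\]
Sum over $x$. We have $\sum\alpha^2=f(s)$, $\sum\beta^2\le f(e)$, and $\|\beta-\chi\|\le\|\psi_s-\psi\|+\|\psi-\chi\|$. So \eqref{basic} and \eqref{gradient} give $f(s)\le f(e)+\ell(s)+C\D$. Together with \eqref{hom} this is \eqref{above}.
\end{proof}

\subsection{Proof of Theorem \ref{compare}}

Proposition \ref{bilinear} and Lemma \ref{entropy} show that
\begin{equation}\label{step}
\B(u_k,v_{k+1})\ge-CZ(F_k-F_{k+1}).
\end{equation}
Summing over $k$ and using \eqref{deriv}, we get $Z'\ge-2CZ\log(1/Z)$. The function $y=\log(1/Z)$ thus satisfies $y'\le2Cy$ on $[0,1]$, whence $y(1)\le e^{2C}y(0)$. This is the assertion with $K=e^{2C}$, for every pair of points with $\nu_n^A(x_0,z)>0$. For other pairs there is nothing to prove. \hfill$\qed$

\section{General case}\label{general}

Theorem \ref{compare} already bounds the return probability of a centered walk from below by a power of $\phi$. To reach \eqref{twosided} we use the fact that a loop can be rotated, so only the middle part of the bridge has to be estimated. We first do this under the additional assumptions
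\begin{equation}\label{extra}
\mu\ \text{is centered},\qquad\sum_g\mu(g)|g|^2<\infty,\qquad S_0\subset\supp\mu,
\end{equation}
which are removed afterwards.

\begin{thm}\label{centered}
Under \eqref{extra} there is $C\ge1$ such that for all $n\ge3$
\[
\frac1C\,\phi(n)\Bigl(\frac{\phi(n)}{\phi(n/C)}\Bigr)^C\le\mu_n(e)\le\sup_x\mu_n(x)\le C\phi(n/C).
\]
\end{thm}

\begin{proof}
The measures $\mu$ and $\nu=\nu^0$ satisfy \eqref{pair}. We keep the notation of Section \ref{reduction}, with $A=G$ and $x_0=z=e$.

\begin{lem}\label{upper}
There is $C$ such that $\|\sigma_j\|^2\le C\phi(j/C)$ for all $j\ge1$ and $\theta\in[0,1]$.
\end{lem}

\begin{proof}
Let $T_\sigma$ be the operator of left convolution by $\sigma$ on $\ell^2(G)$. The group von Neumann algebra has the trace $\tau(T)=\langle T\delta_e,\delta_e\rangle$. The quantities $\|T\|_r=\tau(|T|^r)^{1/r}$, $r\ge1$, are norms and satisfy H\"older's inequality \cite{FK}. Hence
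\[
\|\sigma_j\|^2=\|T_\sigma^j\|_2^2\le\|T_\sigma\|_{2j}^{2j}\le\max\bigl(\|T_\mu\|_{2j}^{2j},\|T_\nu\|_{2j}^{2j}\bigr)=\max\bigl((\check\mu*\mu)_j(e),\phi(j)\bigr).
\]
The measure $\check\mu*\mu$ is symmetric, has finite second moment, and its support contains $S_0$. The sequence $(\check\mu*\mu)_j(e)$ is nonincreasing, because $T_\mu^*T_\mu$ is a positive contraction. It remains to apply result (a) of Section \ref{setup}.
\end{proof}

We return to the theorem. Put $j=\lfloor n/3\rfloor$. By Lemma \ref{upper}, and after enlarging $C$, we have $\|\sigma_j\|^2\le M:=C\phi(n/C)$ for all $\theta$. Since $n-j\ge j$,
\[
\sup_x\sigma_n(x)\le\|\sigma_j\|\,\|\sigma_{n-j}\|\le M.
\]
This proves the upper bound. It also shows that $y(\theta)=\log(M/Z(\theta))$ is nonnegative.

For $\eta,\zeta\in\ell^1(G)$ we have $\eta*\zeta(e)=\zeta*\eta(e)$. Therefore
\[
\B(u_k,v_{k+1})=\bigl(\sigma_k*(\mu-\nu)*\sigma_{n-k-1}\bigr)(e)
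\]
does not depend on $k$, and \eqref{deriv} becomes $Z'=n\B(u_k,v_{k+1})$ for every $k$. As $\|u_j\|=\|v_{n-j}\|=\|\sigma_j\|$, the bounds \eqref{jensen} give
\[
\sum_{k=j}^{n-j-1}(F_k-F_{k+1})=F_j-F_{n-j}\le2y.
\]
This sum has at least $n/3$ terms, so $F_k-F_{k+1}\le6y/n$ for some $k$. Using \eqref{step} with this $k$, we find $y'\le Cy$. Hence $y(1)\le Ky(0)$ with $K=e^C$, that is,
\[
\mu_n(e)\ge\nu_n(e)\Bigl(\frac{\nu_n(e)}M\Bigr)^{K-1}.
\]
Since $\nu_n(e)\ge\nu(e)\phi(n)$, the lower bound follows.
\end{proof}

\noindent
{\it Proof of Theorem \ref{main}.}
By \eqref{factor} we may replace $\mu$ with $\tilde\mu$. We thus assume that $\mu$ is centered and has finite second moment, and that $\rho=1$.

Suppose first that $q=1$. Then for each $g$ we have $\mu_n(g)>0$ for all large $n$. Choose $r$ such that $S_0\subset\supp\mu_i$ for all $i\ge r$. The measure $\mu_r$ satisfies \eqref{extra}. Write a large $n$ as $n=rm+i$ with $r\le i<2r$. Then
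\[
\mu_i(e)\,\mu_{rm}(e)\le\mu_n(e)\le\sup_x\mu_{rm}(x),
\]
and \eqref{twosided} follows from Theorem \ref{centered} applied to $\mu_r$.

Now let $q>1$. The cyclic classes of the walk define a homomorphism from $G$ onto $\mathbb Z/q\mathbb Z$ that maps $\supp\mu$ to $1$. Let $G_0$ be its kernel. On $G_0$ the measure $\mu_q$ satisfies \eqref{nondeg}, has period one, and has finite second moment. We check that it is centered as a measure on $G_0$.

Let $\xi_1,\dots,\xi_q$ be independent with law $\mu$. For $p\in\Hom(G_0,\mathbb R)$ put $d(p)=\mathbb E\,p(\xi_1\cdots\xi_q)$. The homomorphism $p^t(g)=p(tgt^{-1})$ depends only on the coset $tG_0$. Thus, for a fixed $t\in\supp\mu$,
\[
p^t(\xi_1\cdots\xi_q)=p^{\xi_q}(\xi_1\cdots\xi_q)=p(\xi_q\xi_1\cdots\xi_{q-1}).
\]
It follows that $d(p^t)=d(p)$, and so $q\,d(p)=d(\bar p)$ with $\bar p=\sum_{i=0}^{q-1}p^{t^i}$. The function $\bar p$ is the restriction to $G_0$ of an element of $\mathcal H$, namely the composition of $p$ with the transfer homomorphism $G\to G_0/[G_0,G_0]$. Since $\mu$ is centered, $d(\bar p)=0$.

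The case $q=1$ therefore applies to $\mu_q$ on $G_0$. Result (b) of Section \ref{setup} converts the resulting bounds into \eqref{twosided}. \hfill$\qed$

\medskip\noindent
{\it Proof of Corollary \ref{cor}.}
(i) We may take $C$ in \eqref{twosided} to be an integer. Under the first alternative, $\phi(Cn)/\phi(n/C)$ is bounded away from zero. Under the second, $\phi(Cn)^{C+1}\ge\phi(L^iCn)$ for large $n$ as soon as $2^i\ge C+1$, while $\phi(n/C)\le1$.

(ii) By \eqref{factor} it suffices to consider centered $\mu$. Choose $r\ge1$ with $\mu_r(e)>0$ and $\mu_r(g^{-1})>0$, and put $N=n+r$. Condition $N$ independent increments on having product $e$. The conditioned law has relative entropy $\log(1/\mu_N(e))$ with respect to $\mu^{\otimes N}$, and by \eqref{logeq} this is at most $C\Phi(n)$. Under it, the product of any $r$ consecutive increments has the distribution
\[
h\mapsto\mu_r(h)\mu_n(h^{-1})/\mu_N(e).
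\]
There are $\lfloor N/r\rfloor$ disjoint blocks of length $r$, and relative entropy with respect to a product measure is superadditive. Pinsker's inequality then gives
\[
\sum_h\mu_r(h)\Bigl|\frac{\mu_n(h^{-1})}{\mu_N(e)}-1\Bigr|\le C\sqrt{\Phi(n)/n}.
\]
The right-hand side tends to zero because $G$ is amenable. Taking the terms $h=e$ and $h=g^{-1}$ completes the proof. \hfill$\qed$

\begin{thebibliography}{99}

\bibitem{Al92} G. Alexopoulos, A lower estimate for central probabilities on polycyclic groups, \emph{Canad. J. Math.} 44 (1992), 897--910.

\bibitem{Al02} G. Alexopoulos, Random walks on discrete groups of polynomial volume growth, \emph{Ann. Probab.} 30 (2002), 723--801.

\bibitem{Cap} Y. Capdeboscq, Homogenization of a diffusion equation with drift, \emph{C. R. Acad. Sci. Paris S\'er. I} 327 (1998), 807--812.

\bibitem{Car} D. I. Cartwright, On the asymptotic behaviour of convolution powers of probabilities on discrete groups, \emph{Monatsh. Math.} 107 (1989), 287--290.

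\bibitem{DS} R. Dougall, R. Sharp, A non-symmetric Kesten criterion and ratio limit theorem for random walks on amenable groups, \emph{Int. Math. Res. Not.} (2024).

\bibitem{Dun} N. Dungey, Properties of random walks on discrete groups: time regularity and off-diagonal estimates, \emph{Bull. Sci. Math.} 132 (2008), 359--381.

\bibitem{FK} T. Fack, H. Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, \emph{Pacific J. Math.} 123 (1986), 269--300.

\bibitem{Ger} P. Gerl, A local central limit theorem on some groups, in \emph{The First Pannonian Symposium on Mathematical Statistics}, Lecture Notes in Statistics 8, Springer, 1981, 73--82.

\bibitem{Kes} H. Kesten, Full Banach mean values on countable groups, \emph{Math. Scand.} 7 (1959), 146--156.

\bibitem{Leo} C. L\'eonard, A survey of the Schr\"odinger problem and some of its connections with optimal transport, \emph{Discrete Contin. Dyn. Syst.} 34 (2014), 1533--1574.

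\bibitem{Mat} P. Mathieu, Carne--Varopoulos bounds for centered random walks, \emph{Ann. Probab.} 34 (2006), 987--1011.

\bibitem{Nas} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80 (1958), 931--954.

\bibitem{PR} A. Piatnitski, V. Rybalko, Homogenization of nonlocal spectral problems, arXiv preprint, January 2024.

\bibitem{PS00} Ch. Pittet, L. Saloff-Coste, On the stability of the behavior of random walks on groups, \emph{J. Geom. Anal.} 10 (2000), 713--737.

\bibitem{PS02} Ch. Pittet, L. Saloff-Coste, On random walks on wreath products, \emph{Ann. Probab.} 30 (2002), 948--977.

\bibitem{VSC} N. Th. Varopoulos, L. Saloff-Coste, T. Coulhon, \emph{Analysis and Geometry on Groups}, Cambridge University Press, 1992.

\end{thebibliography}

\end{document}
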